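# Counting small patterns in planar and minor-free graphs using coin models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that directed paths, cycles, trees, matchings and independent sets on $k$ vertices can be counted exactly and deterministically in time $2^{O(\sqrt k)}n^{O(1)}$ in every class of graphs excluding a fixed minor. The earlier general techniques lose logarithmic factors in the exponent, and beyond planar graphs they are randomized and do not count. Our starting point is a property of coin models. If the discs met by a random cut are ranked by non-increasing radii, then every disc contributes a constant to the expected sum of ranks.

## 1 Introduction

In a *pattern counting* problem we are given an $n$-vertex graph $G$ and an integer $k$, and we ask how many $k$-vertex subgraphs of a prescribed kind $G$ contains. In general graphs this is #W[1]-hard already for paths [9]. In planar and minor-free graphs, many *decision* problems can be solved in time $2^{O(\sqrt k)}n^{O(1)}$ by bidimensionality [7]. That method needs a large grid minor to determine the answer. It therefore fails for directed paths, for cycles of length exactly $k$, and for counting.

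Three general techniques overcome this obstacle. For directed paths and for cycles they give running times $2^{f(k)}n^{O(1)}$ as follows.

| | Class | $f(k)$ | Deterministic | Counting |
|---|---|---|---|---|
| Fomin et al. [10] | apex-minor-free | $O(\sqrt k\log^2k)$ | no | no |
| Nederlof [17] | planar | $\sqrt k\log^{O(1)}k$ | yes | yes |
| Marx, Pilipczuk, Pilipczuk [15] | minor-free | $\sqrt k\log^{O(1)}k$ | no | no |

See also [3] for weighted problems in planar graphs. For Steiner trees on $k$ vertices, a dedicated decision algorithm achieves $f(k)=O(\sqrt{k\log k})$ on graphs of bounded genus [20].

As far as we know, two questions have remained open. Can patterns be counted, or even found deterministically, with a square root in the exponent in all minor-free classes? And can the logarithmic factors be removed, even for planar graphs?

**Our contribution.** We answer both questions positively. For every fixed graph $H$ we give deterministic algorithms that, in an $H$-minor-free graph, count

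1. directed or undirected paths and cycles on $k$ vertices, in time $2^{O(\sqrt k)}n^{O(1)}$;
2. independent sets, matchings and Steiner trees on $k$ vertices, in time $2^{O(\sqrt k)}n^{O(1)}$; and
3. copies of a given connected $k$-vertex graph of bounded degree, in time $2^{O(\sqrt k\log k)}n^{O(1)}$.

The hidden constants, including the degree of the polynomial, depend on $H$. The exponent $\sqrt k$ has traditionally been called optimal on the basis of the Exponential Time Hypothesis. A refutation of that hypothesis was recently announced [19], so we claim no optimality.

The key idea comes from the work of Nederlof, Pilipczuk and Węgrzycki [18] on generalized coloring numbers. They order the discs of a coin model by non-increasing radii, and use area to bound the number of earlier discs near a given one. We apply this argument to the discs met by a segment. A disc of radius $r$ meets a random cut of a unit square with probability $O(r)$, and its rank on that cut is $O(1+1/r)$. Hence, on some cut, the ranks of the pattern vertices sum to $O(k)$. Only $2^{O(\sqrt k)}$ sets of positive integers have such a sum. This settles the planar case (Section 4). Minor-free graphs have no coin models, so in Section 5 we build a substitute, one scale at a time.

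Several other ideas are borrowed. Random cuts of coin models appear in Har-Peled's proof of the separator theorem [11]. Separators that a solution can cross in few ways were used for Euclidean TSP by de Berg et al. [4]. From Nederlof [17] we take the efficient inclusion–exclusion over parallel cuts, and the device of branching on how many pattern vertices lie in a given set. Vertex weights of small $\ell_2$ norm were used in place of coin radii in [5, 12]. We encode connectivity by the determinant method [6], in an algebraic form similar to [21].

## 2 Preliminaries

We write $V$ for the vertex set of $G$, and $N(U)$ for the set of vertices outside $U$ that have a neighbor in $U$. For a function $s$ on vertices, $s(U)=\sum_{v\in U}s_v$. For directed graphs, minors refer to the underlying undirected graph.

**Coin models and sparse covers.** A *coin model* represents the vertices by closed discs with disjoint interiors, so that adjacent vertices have intersecting discs. Every planar graph has one [14]. Mohar [16] approximates its centers and radii within $\varepsilon$ in deterministic time polynomial in $n$ and $\log(1/\varepsilon)$. The ratio of the radii can be taken to be $2^{O(n\log n)}$ [8]. Slightly inflating the approximate discs gives the following.

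**Theorem 2.1** ([14, 16, 8]). *Given a planar graph, one can compute in polynomial time discs $D(v)$ with rational centers and radii and the following property. For some coin model $D^*$ and some $\delta$ not exceeding its smallest radius, each $D(v)$ contains $D^*(v)$ and lies within distance $\delta$ of it.*

For minor-free graphs we use a result that goes back to Klein, Plotkin and Rao.

**Theorem 2.2** ([13, 1]). *For every $h$ there is an integer $c$ such that the following holds. Given a $K_h$-minor-free graph with positive edge lengths and $\Delta>0$, one can compute deterministically in polynomial time a family of vertex sets, called clusters, such that every ball of radius $\Delta$ lies in some cluster, every vertex lies in at most $c$ clusters, and any two vertices of a cluster are at distance at most $c\Delta$.*

**Small families.** A family of sets is *small* if it has $2^{O(\sqrt k)}$ members, each of size $O(\sqrt k)$. For a nonnegative function $s$, the *$s$-price* of a set $X$ is $\sum_{v\in X}1/s_v$, where $1/0=\infty$.

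**Lemma 2.3.** *There are at most $e^{2\sqrt m}$ sets of positive integers with sum at most $m$, and each has at most $\sqrt{2m}$ elements. Consequently, if $s(W)=O(1)$, then the subsets of $W$ of $s$-price $O(k)$ form a small family.*

*Proof.* A set of $a$ positive integers has sum at least $a^2/2$. For $x=1/\sqrt m$, the number of sets is at most
$$e^{xm}\prod_{i\ge1}(1+e^{-xi})\le e^{xm+1/x}=e^{2\sqrt m}.$$
For the last claim, order $W$ by non-increasing $s$. The position of $v$ is then at most $s(W)/s_v$. ∎

All our small families are closed under subsets and have polynomial-time membership tests. They can thus be listed in time $2^{O(\sqrt k)}n^{O(1)}$.

**Pattern sums.** All our applications are instances of one algebraic problem. Fix a commutative ring $R$ and integers $p\ge1$ and $q\ge0$. A *labelling* of a vertex set is a map $\sigma$ from it to $\{0,\dots,p\}$. Its *support* $\operatorname{supp}\sigma$ is the set of vertices with nonzero labels.

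Give every vertex $2q$ generators, and form the exterior algebra over $R$ on all of them. Thus generators anticommute and square to zero. Elements of even degree commute with everything. Let $\omega_v$ be the product of the generators of $v$ in a fixed order, and let $\omega_A=\prod_{v\in A}\omega_v$.

The linear map $\int_A$ sends $\omega_Am$ to $m$ whenever the monomial $m$ has no generator of $A$. It sends monomials missing a generator of $A$ to zero. We have $\int_{A\cup B}=\int_A\int_B$ for disjoint $A,B$, and $\int_Afg=f\int_Ag$ if $f$ involves no generator of $A$.

The input specifies a *factor* $f_x$ for every vertex and every edge $x$. It depends only on the labels of the vertices of $x$. Its value is an even element that involves only generators of those vertices of $x$ whose labels are nonzero. The *pattern sum* is
$$\Phi_k=\sum_{|\operatorname{supp}\sigma|=k}\ \int_{\operatorname{supp}\sigma}\ \prod_x f_x(\sigma)\ \in R,$$
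where $\sigma$ ranges over the labellings of $V$.

For $U\subseteq V$ and a labelling $\sigma$ of $N(U)$, we define a polynomial in a new variable $t$:
$$F(U,\sigma)=\sum_{\tau}t^{|\operatorname{supp}\tau|}\int_{\operatorname{supp}\tau}\ \prod_{x\text{ meets }U}f_x(\sigma\cup\tau).$$
Here $\tau$ ranges over the labellings of $U$. If $\sigma$ has a larger domain, we restrict it to $N(U)$. We record three immediate facts:

- $F(U,\sigma)$ involves only generators of $\operatorname{supp}\sigma$;
- $F(U,\sigma)$ is the product of $F(U',\sigma)$ over the components $U'$ of $G[U]$; and
- $\Phi_k$ is the coefficient of $t^k$ in $F(V,\emptyset)$.

We always compute modulo $t^{k+1}$. This yields all of $\Phi_0,\dots,\Phi_k$, so we may assume that $k$ exceeds any given constant. A computation is *within budget* if it is deterministic and takes
$$\big((p+1)2^q\big)^{O(\sqrt k)}\,n^{O(1)}$$
steps, where an operation in $R$ counts as one step.

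## 3 Sweeps

Our geometric arguments will show that every pattern crosses at least one of many parallel cuts cheaply. In this section we show how to count each pattern exactly once in that situation. The argument is a version of Nederlof's inclusion–exclusion [17].

A *sweep* of $U$ consists of thresholds $\theta_1<\dots<\theta_T$ and bounded closed intervals $I(v)$ for $v\in U$, such that adjacent vertices have intersecting intervals. Put $\theta_0=-\infty$ and $\theta_{T+1}=\infty$, and let
$$S_j=\{v\in U:\theta_j\in I(v)\},\qquad U_{ij}=\{v\in U:I(v)\subseteq(\theta_i,\theta_j)\}.$$
The sets $S_j$ are the *cuts*. The sets $U_{ij}$ with $i<j$ and $(i,j)\ne(0,T+1)$ are the *slabs*. Observe that $N(U_{ij})\subseteq N(U)\cup S_i\cup S_j$.

Suppose that for each $1\le j\le T$ we are given a small family of subsets of $S_j$. A labelling of $S_j$ is *good* if its support belongs to this family. The empty labellings of $S_0$ and $S_{T+1}$ are also called good.

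**Lemma 3.1.** *Let $\sigma$ be a labelling of $N(U)$ with support of size $O(\sqrt k)$. Suppose we know $F(U_{ij},\sigma\cup\tau_i\cup\tau_j)$ for every slab and all good labellings $\tau_i$ of $S_i$ and $\tau_j$ of $S_j$ that agree on $S_i\cap S_j$. Then we can compute, within budget, the part of $F(U,\sigma)$ contributed by the labellings that are good on at least one of $S_1,\dots,S_T$.*

*Proof.* Let $1\le j\le T+1$ and let $\tau_j$ be a good labelling of $S_j$. Write
$$F(U_{0j},\sigma\cup\tau_j)=P(j,\tau_j)+E(j,\tau_j).\tag{1}$$
Here $P$ collects the labellings of $U_{0j}$ that, together with $\tau_j$, are good on some $S_i$ with $1\le i<j$, and $E$ collects the others. This makes sense because $S_i\subseteq U_{0j}\cup S_j$.

Group the labellings collected by $P$ according to the least such $i$ and their restriction $\tau_i$ to $S_i$. The set $U_{0j}$ is the disjoint union of $U_{0i}$, $S_i\setminus S_j$ and $U_{ij}$, and no edge joins $U_{0i}$ to $U_{ij}$. Given $\tau_i$, the minimality of $i$ constrains only the labels on $U_{0i}$. Therefore
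$$P(j,\tau_j)=\sum_{1\le i<j}\ \sum_{\tau_i}\ t^{|Y|}\int_Y E(i,\tau_i)\cdot F(U_{ij},\sigma\cup\tau_i\cup\tau_j)\cdot\prod_x f_x.\tag{2}$$
In (2), $\tau_i$ ranges over the good labellings that agree with $\tau_j$, and $Y=\operatorname{supp}\tau_i\setminus S_j$. The product is over the vertices and edges that meet $S_i\setminus S_j$ but meet neither $U_{0i}$ nor $U_{ij}$. All their vertices are labelled by $\sigma\cup\tau_i\cup\tau_j$.

For increasing $j$, we compute $P$ from (2) and then, if $j\le T$, we compute $E$ from (1). The answer is $P(T+1,\emptyset)$. There are $(p+1)^{O(\sqrt k)}$ good labellings per cut, and each expression involves the generators of $O(\sqrt k)$ vertices. In all our uses $T$ is polynomial in $n$ and $k$, so the computation is within budget. ∎

The computation uses only ring operations and the maps $\int_Y$. Hence it is also valid modulo any ideal of $R[t]$.

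## 4 Planar graphs

This section contains the proof of the planar case, which also serves as the model for Section 5.

**Theorem 4.1.** *Pattern sums in planar graphs can be computed within budget.*

Take the discs $D(v)$ of Theorem 2.1, with radii $r_v$. Order the vertices by non-increasing $r_v$. Up to the approximation, this is a *Koebe ordering* in the sense of [18]. The *rank* of $v$ in a set $W\ni v$ is its position in $W$ under this ordering. The first lemma is the area argument of [18], applied along a segment.

**Lemma 4.2.** *If all discs of $W$ meet a segment of length at most $w$, then each $v\in W$ has rank at most $16+6w/r_v$ in $W$.*

*Proof.* Put $r=r_v$ and consider $u\in W$ with $r_u\ge r$. The disc $D^*(u)$ has radius at least $r/2$ and is at distance at most $\delta\le r$ from the segment. So it contains a disc of radius $r/2$ all of whose points are within distance $2r$ of the segment. These smaller discs have disjoint interiors and lie in a set of area at most $4rw+4\pi r^2$. Each has area $\pi r^2/4$, so there are at most $16+6w/r$ of them. ∎

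Call an abscissa *critical* if it is the least or the greatest abscissa of some disc $D(v)$, and define critical ordinates likewise. We consider only closed axis-parallel rectangles with critical coordinates. There are $O(n^4)$ of them.

For a rectangle $Q$, let $U_Q$ be the set of vertices whose discs are contained in $Q$. For a side $\ell$ of $Q$, let $W(\ell)$ be the set of vertices whose discs meet $\ell$ and extend strictly beyond the line of $\ell$, away from $Q$. A set $X$ is *cheap for $\ell$* if the ranks in $W(\ell)$ of the vertices of $X\cap W(\ell)$ sum to at most $112k$. A set $X\subseteq N(U_Q)$ is *admissible* for $Q$ if it is cheap for all four sides.

The disc of a vertex of $N(U_Q)$ has a point in $Q$ and a point outside $Q$. The segment between these points leaves $Q$ through some side $\ell$, so the vertex lies in $W(\ell)$. By Lemma 2.3, the admissible sets form a small family and have at most $60\sqrt k$ elements. We may assume that $60\sqrt k\le k$.

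Suppose now that $U_Q\ne\emptyset$. By symmetry, assume that the width $w$ of $Q$ is at least its height. Let $\xi_0<\dots<\xi_T$ be the critical abscissas in $Q$. Removing the open strip between $\xi_{j-1}$ and $\xi_j$ splits $Q$ into two possibly degenerate rectangles. Denote their two new sides by $\ell_j^-$ and $\ell_j^+$.

**Lemma 4.3.** *For every set $Z$ of at most $2k$ vertices there is a $j$ such that $Z$ is cheap for both $\ell_j^-$ and $\ell_j^+$.*

*Proof.* Choose $j$ with probability $(\xi_j-\xi_{j-1})/w$. If $v\in W(\ell_j^-)$, then the horizontal projection of $D(v)$ contains $[\xi_{j-1},\xi_j]$, because its ends are critical. This happens with probability at most $\min(1,2r_v/w)$. By Lemma 4.2, the expected contribution of $v$ to the sum of ranks on $\ell_j^-$ is at most
$$\min(1,2r_v/w)\cdot(16+6w/r_v)\le28.$$
The same holds for $\ell_j^+$. So the two sums have expected total at most $56|Z|\le112k$. ∎

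*Proof of Theorem 4.1.* We compute $F(U_Q,\sigma)$ for all rectangles $Q$, from smaller to larger, and for all $\sigma$ with admissible support $X$. The largest rectangle gives $F(V,\emptyset)$. If $U_Q=\emptyset$, the value is $1$.

Otherwise, sweep $U_Q$ by the horizontal projections of the discs, with thresholds $\theta_j=(\xi_{j-1}+\xi_j)/2$. Declare a labelling $\tau_j$ of $S_j$ good if $X\cup\operatorname{supp}\tau_j$ is cheap for $\ell_j^-$ and $\ell_j^+$. We have
$$S_j=U_Q\cap W(\ell_j^-)=U_Q\cap W(\ell_j^+),$$
so the supports of good labellings form a small family. By Lemma 4.3, every labelling of $U_Q$ with support of size at most $k$ is good on some cut. Thus Lemma 3.1 returns $F(U_Q,\sigma)$ modulo $t^{k+1}$.

It remains to check that its inputs are known. The slab $U_{ij}$ equals $U_{Q'}$, where $Q'\subsetneq Q$ is the part of $Q$ between $\xi_i$ and $\xi_{j-1}$. The support of $\sigma\cup\tau_i\cup\tau_j$ is cheap for the new sides of $Q'$, by goodness. Any other side $\ell'$ of $Q'$ is part of the corresponding side $\ell$ of $Q$. Then $W(\ell')\subseteq W(\ell)$, so ranks can only decrease, and $W(\ell)$ is disjoint from $U_Q$. Hence the support is cheap for $\ell'$ too, and its restriction to $N(U_{Q'})$ is admissible. ∎

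## 5 Minor-free graphs

We now prove the main theorem. Throughout this section, constants may depend on $h$.

**Theorem 5.1.** *For every fixed $h$, pattern sums in $K_h$-minor-free graphs can be computed within budget.*

The coin model served two purposes in Section 4. It supplied radii that obey an area bound, and it kept the number of subproblems polynomial. We recover the first property by a model made of cubes. We recover the second by a recursion that runs at two speeds.

We need a separator theorem with costs. Its proof adapts that of Alon, Seymour and Thomas [2] and is given in Appendix A.

**Proposition 5.2.** *Let $G$ be $K_h$-minor-free, let $\mu,\rho\colon V\to\mathbb Q_{\ge0}$, and let $L>0$ be a rational with $\|\rho\|_2\le L$. In polynomial time one can find $S\subseteq V$ with $\rho(S)\le h^2L$ such that every component $K$ of $G-S$ has $\mu(K)\le\mu(V)/2$.*

We call $\mu(K)$ the *mass* of $K$. Let $c$ be the constant of Theorem 2.2.

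**Lemma 5.3.** *There is a constant $\alpha$ with the following property. Given a $K_h$-minor-free graph $G$, a function $\mu\colon V\to\mathbb Q_{\ge0}$ and an integer $b\ge8$, one can compute in polynomial time closed axis-parallel cubes $D(v)\subseteq\mathbb R^c$, of side lengths $2r_v$, such that:*

*(a) adjacent vertices have intersecting cubes;*

*(b) $\sum_v r_v^2\le\alpha b^4$; and*

*(c) if $\theta_1,\dots,\theta_c\in(0,1)$ and the cubes of a connected set $K$ avoid all the hyperplanes $x_i=\theta_i$, then $\mu(K)\le\mu(V)/b$.*

*Proof.* We first choose the radii. Call $S$ *shattering* if all components of $G-S$ have mass at most $\mu(V)/(2b)$. Given $\rho$ with $\|\rho\|_2\le L$, apply Proposition 5.2 in rounds to all components of larger mass. There are fewer than $2b$ of them in each round, and $\lceil\log_2 2b\rceil\le b$ rounds suffice. So we can find a shattering set $S$ with $\rho(S)\le\kappa L$, where $\kappa=2b^2h^2$.

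Put $\rho^0=0$ and $L_j=n+(\kappa+1)j$. Given $\rho^j$ with $\|\rho^j\|_2\le L_j$, find a shattering set $A_{j+1}$ with $\rho^j(A_{j+1})\le\kappa L_j$, and set $\rho^{j+1}=\rho^j+\mathbf 1_{A_{j+1}}$. Then
$$\|\rho^{j+1}\|_2^2\le L_j^2+2\kappa L_j+n\le L_{j+1}^2.$$
After $n$ steps let $\pi_v=(\rho^n_v+1)/n$. We have $\|\pi\|_2\le\kappa+3$, and $v$ lies in at most a $\pi_v$ fraction of the sets $A_1,\dots,A_n$.

Next we choose the centers, using a standard construction from dimension theory. Give each edge $uv$ the length $(\pi_u+\pi_v)/2$, and apply Theorem 2.2 with $\Delta=1/(2c+2)$. For a cluster $C$ put
$$\varphi_C(v)=\min\{\Delta,\operatorname{dist}(v,V\setminus C)\}.$$
Let $\varphi_1(v)\ge\varphi_2(v)\ge\dots$ be these values in sorted order, padded with zeros. Then $\varphi_1(v)=\Delta$ and $\varphi_{c+1}(v)=0$. The functions $\varphi_C$ are $1$-Lipschitz, and hence so are the $\varphi_i$. For $g_i=\varphi_i-\varphi_{i+1}$ we obtain
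$$\sum_{i=1}^c g_i(v)=\Delta,\qquad |g_i(u)-g_i(v)|\le\pi_u+\pi_v\quad\text{for every edge }uv.$$
Let $D(v)$ have center $\frac c\Delta(g_1(v),\dots,g_c(v))$, and let $r_v=\frac c\Delta\pi_v$. This gives (a) and (b).

For (c), fix $z\in K$. Some coordinate $i$ of the center of $D(z)$ is at least $1$. By (a) and connectivity, all cubes of $K$ lie in the half-space $x_i>\theta_i$. So $\pi_v<g_i(v)\le\Delta$ for all $v\in K$. In particular, the set $\mathcal T(v)$ of the $i$ clusters with the largest values $\varphi_C(v)$ is well defined, and these clusters contain $v$.

Suppose that $\mathcal T(u)\ne\mathcal T(v)$ for adjacent $u,v\in K$. Take $C\in\mathcal T(u)\setminus\mathcal T(v)$ and $C'\in\mathcal T(v)\setminus\mathcal T(u)$. Then $\varphi_C-\varphi_{C'}$ exceeds $\pi_u$ at $u$ and is below $-\pi_v$ at $v$. This contradicts the Lipschitz property. Hence $K$ lies in a single cluster.

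For $v\in K$, the values of $\pi$ on a shortest $z$–$v$ path therefore sum to at most $c\Delta+\Delta=1/2$. So $v$ is connected to $z$ in $G-A_j$ for at least half of the indices $j$. Averaging over $j$ gives $\mu(K)/2\le\mu(V)/(2b)$. ∎

We now define the counterpart of a rectangle. Put $\gamma=2^{21}\alpha$. A *region* is a nonempty set $U\subseteq V$ together with a function $s\colon N(U)\to\mathbb Q_{\ge0}$ satisfying $s(N(U))\le4c$. A subset of $N(U)$ is *cheap* if its $s$-price is at most $4c\gamma k$. The *table* of the region lists $F(U,\sigma)$ for all $\sigma$ with cheap support. By Lemma 2.3, the cheap sets form a small family.

To *mark* a set $B$ means to multiply the factor of each vertex of $B$ by a new variable $y$ whenever its label is nonzero. The degree in $y$ then records the number of support vertices in $B$.

**Lemma 5.4.** *Let $k$ be sufficiently large. Let $(U,s)$ be a region, let $\emptyset\ne M\subseteq U$, let $b$ be an integer with $8\le b\le k^{1/10}$, and put $\lambda=\lfloor(8/b)^4k\rfloor$. In polynomial time one can compute a set $B\subseteq U$ of size $k^{O(1)}$ and $k^{O(1)}$ families of regions, called children, such that:*

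*(a) the children in one family are pairwise disjoint subsets of $U$;*

*(b) every child $U'$ satisfies $|U'\cap M|\le2|M|/b$; and*

*(c) after marking $B$, the table of $U$ modulo $t^{k+1}$ and $y^{\lambda+1}$ can be computed from the tables of the children within budget, using ring operations and the maps $\int$.*

For $b=8$ we have $\lambda=k$. In that case (c) gives the whole table modulo $t^{k+1}$, and no marking is needed.

*Proof.* Let $\mu$ equal $s/(4c)$ on $N(U)$, equal $1/|M|$ on $M$, and vanish elsewhere. Then $\mu(V)\le2$. Take the cubes of Lemma 5.3, and put $T=16k$.

Call $v$ *big* if $r_v\ge1/(T+1)$, and let $B$ be the set of big vertices of $U$. The area bound gives $|B|\le\alpha b^4(T+1)^2$. Put $s^*_v=r_v/(16\alpha b^4)$ for big vertices and $s^*_v=0$ for the others.

Consider the hyperplanes $x_i=j/(T+1)$ for $1\le j\le T$. We identify each of them with the set of vertices whose cubes meet it. A hyperplane $\Pi$ is *narrow* if $s^*(\Pi)\le1$. The following claim replaces Lemma 4.3.

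**Claim.** *Let $Z$ have at most $2k$ vertices, at most $2\lambda$ of which are big. In every coordinate there is a narrow hyperplane $\Pi$ such that $Z\cap\Pi$ has $s^*$-price at most $\gamma k$.*

To prove the claim, choose $j$ uniformly at random. A vertex that is not big meets at most two of the $T$ hyperplanes. A big vertex meets at most $2r_v(T+1)+1\le4r_vT$ of them. Consequently:

- $Z\cap\Pi$ contains a vertex that is not big with probability at most $4k/T=1/4$;
- the expectation of $s^*(\Pi)$ is at most $\sum_v4r_v^2/(16\alpha b^4)\le1/4$; and
- the expected price of the big vertices of $Z\cap\Pi$ is at most $2\lambda\cdot64\alpha b^4\le\gamma k/4$.

By Markov's inequality, the choice fails with probability at most $3/4$. This proves the claim.

A *box of level $d$* is a product of $c$ open intervals of the following form. In each of the first $d$ coordinates, the interval has at least one finite end, and its finite ends are positions of narrow hyperplanes. In the other coordinates the interval is $\mathbb R$. There are $k^{O(1)}$ boxes, and each is bounded by at most $2c$ hyperplanes.

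Let $U_Q$ be the set of vertices of $U$ whose cubes lie in the box $Q$. Call $X\subseteq N(U_Q)$ *admissible* for $Q$ if $X\cap N(U)$ is cheap and $X\cap\Pi$ has $s^*$-price at most $\gamma k$ for every hyperplane $\Pi$ bounding $Q$. Every vertex of $N(U_Q)\setminus N(U)$ meets such a hyperplane. So the admissible sets form a small family, by Lemma 2.3. For large $k$ they have at most $k^{3/5}\le\lambda\le k$ elements.

*The children.* Each box $Q$ of level $c$ gives one family, consisting of the components $U'$ of $G[U_Q]$. Let $W$ be the set of vertices of $N(U')$ that meet no hyperplane bounding $Q$, so that $W\subseteq N(U)$. Put $s'=2s$ on $W$ and $s'=s^*$ on $N(U')\setminus W$.

The set $U'\cup W$ is connected and avoids a hyperplane in every coordinate. By Lemma 5.3(c), its mass is at most $2/b$. This proves (b). It also gives $s(W)\le8c/b\le c$, and hence
$$s'(N(U'))\le2s(W)+2c\le4c.$$
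Thus $(U',s')$ is a region.

If $X$ is admissible for $Q$, then the $s'$-price of $X\cap N(U')$ is at most
$$\tfrac12\cdot4c\gamma k+2c\cdot\gamma k=4c\gamma k.$$
So for every $\sigma$ with admissible support, $F(U_Q,\sigma)$ is a product of entries from the tables of the children.

*The table of $U$.* We now treat the boxes of levels $d=c-1,\dots,0$ in turn. Let $Q$ have level $d$, and let $\sigma$ have admissible support $X$. Sweep $U_Q$ along coordinate $d+1$, with the narrow hyperplanes $\Pi_1,\Pi_2,\dots$ as thresholds. Declare $\tau_j$ good if $(X\cup\operatorname{supp}\tau_j)\cap\Pi_j$ has $s^*$-price at most $\gamma k$. The supports of good labellings form a small family.

Modulo $t^{k+1}$ and $y^{\lambda+1}$, a labelling $\tau$ of $U_Q$ contributes only if its support has at most $k$ vertices, at most $\lambda$ of which are big. By the claim, applied to $X\cup\operatorname{supp}\tau$, every such labelling is good on some cut. Hence Lemma 3.1 returns $F(U_Q,\sigma)$ modulo these two monomials.

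Its inputs are known. Each slab is $U_{Q'}$ for a box $Q'$ of level $d+1$. The newly labelled vertices lie in $U_Q$, so they belong neither to $N(U)$ nor to a hyperplane bounding $Q$. The conditions for the new hyperplanes hold by goodness. So the supports that occur are admissible for $Q'$.

The box of level $0$ yields the table of $U$. ∎

Using Lemma 5.4 with $b=8$ throughout would create $k^{O(\log n)}$ regions, which is too many. With $b\approx k^{1/10}$ there would be only polynomially many, but we would miss the patterns that have more than $\lambda$ vertices in $B$. Those patterns can be handled with $b=8$, because eliminating $B$ uses up many of their vertices.

*Proof of Theorem 5.1.* Put $b=\lfloor k^{1/10}\rfloor$ and $\lambda=\lfloor(8/b)^4k\rfloor$, so that $\lambda\ge k^{3/5}$. We describe a procedure $\mathsf{Solve}(U,s,m)$, for $m\le k$, that works over any commutative coefficient ring. It returns the table of $(U,s)$ truncated to degree at most $m$ in $t$. For $m<0$ it returns zero. The initial call has $U=V$ and $m=k$.

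For $m\ge0$, apply Lemma 5.4 with $M=U$ and the above $b$. Mark the resulting set $B$ with a new variable $y$. We compute the coefficients of $t^iy^j$, for $i\le m$, in two branches.

*Fast branch: $j\le\lambda$.* Call $\mathsf{Solve}$ on every child with the same $m$, over the ring $R[y]/(y^{k+1})$. Lemma 5.4(c) gives the required coefficients.

*Slow branch: $j>\lambda$.* If $B=\emptyset$, these coefficients vanish. Otherwise, start again from $U$. To every current region $U'$ that meets $B$, apply Lemma 5.4 with parameter $8$ and $M=U'\cap B$, and continue with its children. Each application divides $|U'\cap B|$ by at least $4$. So after $O(\log k)$ generations all regions are disjoint from $B$. Call $\mathsf{Solve}$ on these final regions with $m-\lambda$ in place of $m$, and assemble the results by Lemma 5.4(c).

To see that this branch is correct, give the monomial $t^iy^j$ the *weight* $i-j$. All monomials that occur have nonnegative weight, and weights add under multiplication. The tables of the final regions do not involve $y$, so the terms lost by truncating them have weight greater than $m-\lambda$. Every resulting error in the table of $U$ thus has weight greater than $m-\lambda$. The monomials with $i\le m$ and $j>\lambda$ have smaller weight, so their coefficients are correct.

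Finally, combine the two branches and set $y=1$.

For the running time, follow a chain of nested regions. A fast step divides $|U|$ by at least $b/2$, so the chain has $O(1+\log n/\log k)$ fast steps. A slow branch decreases $m$ by $\lambda$, so the chain enters $O(k^{2/5})$ slow branches, each with $O(\log k)$ steps. The length of the chain is therefore at most
$$\ell=O\big(\log n/\log k+k^{2/5}\log k\big).$$
By Lemma 5.4(a), a region in the recursion is determined by one of its vertices together with the branch and the family chosen at each step. So the number of regions is at most
$$n\cdot k^{O(\ell)}=n^{O(1)}\,2^{O(k^{2/5}\log^2k)}.$$
At most $\ell+1$ marking variables are in use at any time, each with degree at most $k$. An operation in the current ring thus costs $k^{O(\ell)}$ operations in $R$. Since $k^{2/5}\log^2k=O(\sqrt k)$, the whole computation is within budget. ∎

## 6 Applications

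We now derive results 1–3 from Theorem 5.1. We work in $R=\mathbb Z/N\mathbb Z$, where $N=2^{n^{O(1)}}$ exceeds the answer, so ring operations take polynomial time. Factors that are not specified equal $1$. The edge factors described below apply when both ends have nonzero labels.

**Proposition 6.1.** *In $H$-minor-free graphs, each of the following kinds of $k$-vertex objects can be counted in time $2^{O(\sqrt k)}n^{O(1)}$: independent sets, matchings, trees containing a given set of terminals, and directed or undirected paths and cycles.*

*Proof.* We use $p=1$. For independent sets take $q=0$ and $f_{uv}=0$. For matchings take $q=1$ and $f_{uv}=1+\omega_u\omega_v$.

For trees take $q=1$, with $\omega_v=a_vb_v$. Replace each edge by two opposite arcs, and fix a terminal $z$ as the root. An arc from $u$ to $v$ contributes
$$1+a_v(b_v-b_u)$$
to the factor of its edge. The root has factor $\omega_z$ when labelled $1$, and every terminal has factor $0$ when labelled $0$.

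Expanding the product selects a set of arcs. The generators $a_v$ force exactly one selected arc to enter each support vertex other than $z$, and none to enter $z$. If the arcs contain a cycle, then the forms $b_v-b_u$ along it sum to zero, so their product vanishes. Otherwise the arcs form a tree directed away from $z$. Multiply its terms from the root outwards. Each $b_u$ is already present when an arc leaves $u$, so the product is exactly $\omega_{\operatorname{supp}\sigma}$. Thus every tree is counted once. If there are no terminals, sum over all roots and divide by $k$.

For directed paths from $z$ to $z'\ne z$, take $q=2$. Let $o_v$ be the product of the two additional generators, so that $\omega_v=a_vb_vo_v$. An arc now contributes $1+o_ua_v(b_v-b_u)$. The vertices $z$ and $z'$ have factors $a_zb_z$ and $o_{z'}$ when labelled $1$, and $0$ otherwise. As before, the selected arcs form a tree directed away from $z$. In addition, exactly one arc leaves each support vertex other than $z'$, and none leaves $z'$. So the tree is a path from $z$ to $z'$.

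Summing over all pairs $z,z'$ counts the directed paths. Summing over the arcs from $z'$ to $z$ and dividing by $k$ counts the directed cycles. For the undirected versions, use both orientations of each edge and divide by $2$. ∎

**Proposition 6.2.** *The copies of a connected $k$-vertex graph $P$ of maximum degree $d$ in an $H$-minor-free graph can be counted in time $2^{O(\sqrt k(d+\log k))}n^{O(1)}$.*

*Proof.* Take $p=k$ and $q=d$, and identify the nonzero labels with the vertices of $P$. Split $\omega_v$ into $d$ products of two generators. If $v$ has label $a$, assign one such product $o_{v,a'}$ to each neighbor $a'$ of $a$ in $P$, and let $f_v$ be the product of the remaining ones. If the ends of an edge $uv$ have labels $a,a'$ that are adjacent in $P$, put $f_{uv}=1+o_{u,a'}o_{v,a}$.

A term survives, with value $1$, exactly when each vertex labelled $a$ has one selected edge towards each label adjacent to $a$. Adjacent labels are then used equally often. Since $P$ is connected and the support has $k$ vertices, every label is used once. So $\Phi_k$ counts the injective homomorphisms from $P$ to $G$. If this number is nonzero, then $P$ is $H$-minor-free, and we divide by the same quantity computed for $G=P$. ∎

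Integer edge weights in $\{0,\dots,W\}$ can be included at a cost polynomial in $W$. It suffices to multiply the term selecting an edge of weight $w$ by $x^w$, for a new variable $x$. This counts the solutions of each total weight.

One difference between the two main proofs remains. In a planar graph a single coin model serves all scales, while in Section 5 the cubes are rebuilt at every step. This makes the degree of the polynomial depend on $H$. We do not know whether the bound $2^{O_H(\sqrt k)}n^{C}$ holds for counting with an absolute constant $C$.

## Appendix A Separators with costs

The following is the argument of Alon, Seymour and Thomas [2], with costs in place of cardinalities.

*Proof of Proposition 5.2.* Call a set *heavy* if its mass exceeds $\mu(V)/2$. If $G$ has no heavy component, return the empty set. Otherwise we maintain connected sets $C_1,\dots,C_j$, pairwise disjoint and pairwise adjacent, and a heavy component $K$ of $G-\bigcup_iC_i$, such that
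$$\rho(C_i\cap N(K))\le hL\quad\text{for all }i.$$
Initially $j=0$. We always have $j<h$, because $G$ has no $K_h$ minor.

At the start of a round, discard the sets $C_i$ that have no neighbor in $K$. For $v\in K$, let $d_i(v)$ be the least total $\rho$-cost of the vertices of a path in $G[K]$ from a neighbor of $C_i$ to $v$. We define a set $A\subseteq K$ in one of two ways.

*Case 1: some $v\in K$ has $d_i(v)\le L$ for all $i$.* Let $A$ be the union of the corresponding paths, or $\{v\}$ if $j=0$. Then $A$ is connected and adjacent to every $C_i$.

*Case 2: there is no such vertex.* For each $i$, choose $\theta_i\in[0,L)$ so that the set
$$A_i=\{v\in K: d_i(v)-\rho_v\le\theta_i<d_i(v)\}$$
has cost at most $L$. For a uniformly random $\theta_i$ the expected cost is at most $\sum_v\rho_v^2/L\le L$, and there are only $O(n)$ different sets to try. Let $A=\bigcup_iA_i$. If a component of $G[K\setminus A]$ contains a neighbor of $C_i$, then induction along paths shows that all its vertices satisfy $d_i\le\theta_i$. Hence no such component is adjacent to all the sets $C_i$.

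In both cases $\rho(A)\le hL$, and so $\rho(N(K)\cup A)\le h^2L$. If $G[K\setminus A]$ has no heavy component, return $N(K)\cup A$. Otherwise let $K'$ be its heavy component.

In Case 1, add $A$ to the list of sets and replace $K$ by $K'$.

In Case 2, choose $C_i$ with no neighbor in $K'$. Replace it by the component $C_i'$ of $G[C_i\cup(K\setminus K')]$ that contains it. The new heavy component $K''$ satisfies $K'\subseteq K''\subsetneq K$. Every neighbor of $C_i'$ in $K''$ lies in $K'$, since otherwise it would belong to $C_i'$. Therefore $C_i'\cap N(K'')\subseteq A$, and the invariant is preserved.

The heavy component shrinks in every round, so the process ends after at most $n$ rounds. ∎
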